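\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\hn}{\mathcal{H}^n}
\newcommand{\haus}[1]{\mathcal{H}^{#1}}
\newcommand{\pM}{\partial M}
\newcommand{\om}{\Omega}
\newcommand{\s}{\Sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{Vol}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
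\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\title{Min-max construction of capillary hypersurfaces in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every compact Riemannian manifold with boundary, of dimension $n+1\ge3$, contains a hypersurface whose mean curvature and contact angle are arbitrarily assigned smooth functions. Its singular set has dimension at most $n-7$ in the interior and at most $n-5$ on the boundary. No convexity or genericity is assumed. The proof is a min-max construction in which a penalization argument does the work of the replacements of Almgren and Pitts.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main result}
Let $(M,g)$ be a compact Riemannian manifold of dimension $n+1$ with boundary, and let $N$ be the exterior unit normal to $\pM$. Given $\theta\colon\pM\to(0,\pi)$ and $h\colon M\to\R$, the capillarity energy of a set $\om\subset M$ is
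\begin{equation}\label{eq:F}
F(\om)=\hn(\partial^*\om\setminus\pM)+\int_{\partial^*\om\cap\pM}\cos\theta\,d\hn-\int_\om h .
\end{equation}
The interface of a smooth critical point has mean curvature $h$ and meets $\pM$ at the angle $\theta$. In general $\emptyset$ and $M$ are the only local minimizers of $F$, so such interfaces have to be found by min-max. For the area functional on a closed manifold this was done by Almgren and Pitts \cite{Pitts} and, in all dimensions, by Schoen and Simon \cite{SS}. We refer to \cite{ZZ,BW,DCLZZ} for prescribed mean curvature without boundary, and to \cite{LZ,SWZ} for the case $\theta=\pi/2$.

For other angles the min-max theorems are three-dimensional. De Masi and De Philippis \cite{DD} found a minimal surface with any constant contact angle in a bounded convex subset of $\R^3$, and raised the question of removing the convexity and the restriction on the dimension. At the same time Li, Zhou and Zhu \cite{LZZ} treated constant $h$ and $\theta$ in compact $3$-manifolds, for an open and dense set of metrics. Recently Wang and Zhang \cite{WZ} built a regularity theory for stable capillary minimal hypersurfaces in a Euclidean half-space. They remark that it provides the basis for extending \cite{DD,LZZ} to ambient dimension five. A Riemannian theory for stable minimal hypersurfaces with $\theta=\pi/2$ is given in \cite{BLPS}, where the capillary version is posed as a question.

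We prove existence in every dimension, for every metric, and for all smooth $\theta$ and $h$. Following \cite{WZ}, put
\[
n(\theta)=\begin{cases}
7&\text{if }|\theta-90^\circ|<4.580^\circ,\\
6&\text{if }4.580^\circ\le|\theta-90^\circ|<16.664^\circ,\\
5&\text{otherwise,}
\end{cases}
\qquad\qquad n_*=\min_{x\in\pM}n(\theta(x))\ge5 .
\]
A set of negative dimension is understood to be empty.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a smooth compact connected Riemannian manifold with boundary, of dimension $n+1\ge3$, and let $\theta\colon\pM\to(0,\pi)$ and $h\colon M\to\R$ be smooth. Then there are a closed set $S\subset M$ with
\begin{equation}\label{eq:dim}
\dim_{\mathcal H}(S\setminus\pM)\le n-7,\qquad \dim_{\mathcal H}(S\cap\pM)\le n-n_*,
\end{equation}
and a non-empty smooth hypersurface $\s$ of finite area, properly immersed in $M\setminus S$, with unit normal $\nu$ and $\partial\s\subset\pM$, such that
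\[
H_\s=h\quad\text{on }\s,\qquad \nu\cdot N=\cos\theta\quad\text{on }\partial\s .
\]
At most two sheets of $\s$ pass through any point, and they touch there in the sense of Definition \ref{def:cap}(ii). With suitable integer multiplicities and wetted region, $\s$ has energy equal to the min-max value of $F$.
\end{theorem}

In particular $\s$ is compact and smooth if $n\le4$. As in \cite{LZ,LZZ}, in an arbitrary container $\s$ may be tangent to $\pM$ at interior points, and it may be closed. Neither happens in the setting of \cite{DD}, whose main theorem is contained in the case $n=2$ of the next statement.

\begin{corollary}\label{cor:main}
Let $n\ge2$, and let $M\subset\R^{n+1}$ be the closure of a bounded domain whose boundary is of class $C^{2,\alpha}$ and has non-negative mean curvature. For every constant $\theta\in(0,\pi/2)$ there are a closed set $S$ satisfying \eqref{eq:dim} and a minimal hypersurface $\s$ in $M\setminus S$, with $\emptyset\ne\partial\s\subset\pM$, whose exterior conormal satisfies $\eta\cdot N=\sin\theta$. The interior of $\s$ is embedded and disjoint from $\pM$, and $\s$ is the interface of a set of finite perimeter.
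\end{corollary}

We do not exclude that two portions of $\partial\s$ are tangent to each other; this is also allowed in \cite{LZZ,WZ}. Nor do we claim that $n-n_*$ is optimal. Some boundary singular set must be expected, since singular minimizing capillary cones exist for $n\ge7$ \cite{FTW}.

\subsection{Outline of the argument and plan of the paper}
As in \cite{DD}, we let the interface and the wetted region converge separately. We also record the orientation and the enclosed region, and call the resulting objects triples (Sections \ref{sec:not} and \ref{sec:angle}). In Sections \ref{sec:stat} and \ref{sec:am} we adapt the pull-tight and combinatorial arguments of \cite{Pitts,CD} to finite chains of sets. They give a stationary triple which is almost minimizing near all points but one.

The usual way to prove regularity is to build replacements and to identify them with the min-max limit by unique continuation. This step is delicate when sheets can touch each other or $\pM$ on large sets, and such contact is what the hypotheses of \cite{DD,LZZ} on the container rule out. The main new point of this paper, in Section \ref{sec:pen}, is that the step can be avoided. We add to Pitts' constrained minimization a small quadratic term which keeps the \emph{energy measure} of the competitor near that of the min-max limit. The minimizer turns out to be an exact capillary hypersurface for a nearby conformal metric, and to be stable up to a zero-order term. Thus the min-max limit is itself a limit of regular, almost stable solutions. The device is in the spirit of Ekeland's principle \cite{Ek} and of the selection principle of Cicalese and Leonardi \cite{CL}.

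What is then needed is a compactness theorem for curved containers and variable $\theta$ and $h$, which we prove in Section \ref{sec:comp}. The capillary tilt function and the truncation used there are due to Wang and Zhang \cite{WZ}, the use of De Giorgi's iteration to Bellettini \cite{Bel}, and the slicing argument to Schoen and Simon \cite{SS}. We arrange the iteration so that it tolerates the lower order terms and also removes isolated singularities. The proofs are completed in Section \ref{sec:reg}.

\section{Notations}\label{sec:not}

\subsection{Basic notations}
We set $a=\cos\theta$ and extend it smoothly to $M$, with $|a|\le a_*<1$. We call $(g,a,h)$ the \emph{data}. Open subsets of $M$ are relatively open. A vector field is \emph{tangential} if $X\cdot N=0$ on $\pM$. Coordinates on $\R^{n+1}$ are $x_0,\dots,x_n$, and $\HH=\{x_0\le0\}$, $P=\{x_0=0\}$. Data on $\R^{n+1}$ or $\HH$ are \emph{flat} if $g$ is Euclidean, $a$ is a constant $a_0=\cos\theta_0$, and $h=0$. We write $\C$ for the class of subsets of $M$ of finite perimeter, and $d(E,E')=\vol(E\triangle E')$.

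\subsection{Triples}
An \emph{oriented varifold} $V$ is a Radon measure on the bundle of co-oriented tangent hyperplanes. We write its points as $(x,\nu)$, with $\nu$ the unit normal, and denote its projection to $M$ by $\|V\|$. A \emph{triple} $T=(V,\psi,\chi)$ consists of an oriented varifold and measurable functions $\psi\colon\pM\to[0,1]$ and $\chi\colon M\to[0,1]$ such that
\begin{equation}\label{eq:green}
\int_M\chi\dive X=\int X\cdot\nu\,dV+\int_{\pM}\psi\,X\cdot N\qquad\text{for all }X\in C^1_c .
\end{equation}
Triples in an open set are defined in the same way, and convergence of triples is weak* convergence of the three components. A set $\om\in\C$ defines a triple $T(\om)$: here $V$ is carried by $\partial^*\om\setminus\pM$ with the exterior normal, $\chi$ is the indicator of $\om$, and $\psi$ is its trace.

\subsection{Capillarity energy}
The \emph{energy measure} and the energy of a triple are
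\[
e_T=\|V\|+a\psi\,\hn\llcorner\pM,\qquad F(T)=e_T(M)-\int_Mh\chi .
\]
We write $e_\om$ for $e_{T(\om)}$. Fix a smooth field $Y$ with $|Y|\le a_*$ and $Y=aN$ on $\pM$. By \eqref{eq:green}, for smooth $w$,
\[
\int w\,de_T=\int w\,(1-Y\cdot\nu)\,dV+\int_M\chi\dive(wY).
\]
By Reshetnyak's theorem, $\om\mapsto\int w\,de_\om$ is therefore $d$-lower semicontinuous when $w\ge0$, and so is $F$. Taking $w=1$ we also get
\begin{equation}\label{eq:coercive}
F(T)\ge(1-a_*)\|V\|(M)-C\int_M\chi .
\end{equation}

\begin{lemma}[Pasting]\label{lem:paste}
Let $E,E'\in\C$ and let $\xi\colon M\to[0,1]$ be Lipschitz. For some $t\in(0,1)$, the set $\om$ which equals $E$ on $\{\xi>t\}$ and $E'$ elsewhere belongs to $\C$, and
\[
F(\om)\le F(E')+\int\xi\,d(e_E-e_{E'})+(\Lip\xi+\sup|h|)\,d(E,E').
\]
\end{lemma}

\begin{proof}
For almost every $t$,
\[
e_\om(M)\le e_E(\{\xi>t\})+e_{E'}(\{\xi\le t\})+\hn\big(\{\xi=t\}\cap(E\triangle E')\big).
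\]
Integrate over $t\in(0,1)$ and use the coarea formula.
\end{proof}

\section{Contact angle condition for triples}\label{sec:angle}

The first variation of $F$ along the flow of a tangential field $X$ is
\[
\delta F(T)[X]=\int\big(\dive_{\nu^\perp}X-h\,X\cdot\nu\big)\,dV+\int_{\pM}\psi\dive_{\pM}(aX).
\]
We say that $T$ is \emph{stationary} in $U$ if this vanishes whenever $X$ has compact support in $U$.

For a hypersurface with unit normal $\nu$, we write $A=D\nu$ for the second fundamental form, $H=\tr A$, and $\eta$ for the exterior conormal.

\begin{defi}[Capillary hypersurface]\label{def:cap}
A \emph{capillary hypersurface} in an open set $U$ is a smooth proper immersion $\iota\colon\s\to U$ of an $n$-manifold with boundary, with a unit normal $\nu$, such that:
\begin{enumerate}
\item[(i)] $H=h$ on $\s$, $\iota(\partial\s)\subset\pM$, and $\nu\cdot N=a$ on $\partial\s$;
\item[(ii)] if $p\ne p'$ and $\iota(p)=\iota(p')$, then either $p,p'\notin\partial\s$ and $\nu(p)+\nu(p')=0$, or $p,p'\in\partial\s$ and $\nu(p)+\nu(p')=2aN$.
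\end{enumerate}
On $\partial\s$ we have $N=\sin\theta\,\eta+\cos\theta\,\nu$, and we set $q=-\cot\theta\,A(\eta,\eta)$. For $\kappa\ge0$, we call $\s$ \emph{$\kappa$-stable} if
\begin{equation}\label{eq:stab}
\int_\s|A|^2f^2+\int_{\partial\s}qf^2\le\int_\s|\nabla f|^2+\kappa\int_\s f^2+\kappa\int_{\partial\s}f^2
\end{equation}
for all Lipschitz $f$ with compact support in $\s$. \emph{Stable} means $0$-stable.
\end{defi}

The second alternative in (ii) says that the two boundaries are tangent and have opposite co-orientations in $\pM$. By (ii), $\iota$ is at most two-to-one and $(\iota,\nu)$ is an embedding.

\begin{defi}[Regular triples]
A triple is \emph{regular} in $U$ if it is stationary in $U$ and $V=(\iota,\nu)_\#(m\hn)$ over $U$, where $\s$ is a capillary hypersurface in $U\setminus S$, the set $S$ is closed in $U$ and either finite or $\haus{n-2}$-negligible, and $m\colon\s\to\{1,2,\dots\}$ is locally constant. If moreover $\s$ is $\kappa$-stable, we write $T\in\RR_\kappa(U)$.
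\end{defi}

Note that $\s$ can be recovered as the support of $V$ over $U\setminus S$. Hence local descriptions of a given triple fit together.

\subsection{Monotonicity and tangent triples}
Around $x\in M$ take coordinates in which $x=0$, $g(0)$ is Euclidean, and $M$ is $\HH$ if $x\in\pM$. A \emph{tangent triple} at $x$ is a limit of dilations of $T$ by factors tending to infinity. An \emph{axis} of a triple on $\R^{n+1}$ or $\HH$ is a linear subspace $L$, contained in $P$ in the second case, such that $\nu\perp L$ for $V$-almost every $(y,\nu)$. The following facts are standard; we recall their derivation in Appendix \ref{app}.

\begin{proposition}\label{prop:mono}
Let $T$ be stationary in $U$.
\begin{enumerate}
\item[(a)] $\|V\|(B_r(x))\le Cr^n$ for small $r$, locally uniformly in $x\in U$.
\item[(b)] Tangent triples exist at every point. They are stationary for flat data, and $y\cdot\nu=0$ almost everywhere for their varifolds.
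\item[(c)] For every integer $k$, the points at which no tangent triple has an axis of dimension greater than $k$ form a set of Hausdorff dimension at most $k$.
\end{enumerate}
\end{proposition}

\begin{rem}\label{rem:cut}
Let $T$ be regular in $U$ and let $U'\Subset U$. By (a), there are Lipschitz functions $0\le\varpi_j\le1$ which vanish near $S\cap\overline{U'}$, tend to $1$ outside $S$, and satisfy $\int_{U'}|\nabla\varpi_j|^2\,d\|V\|\to0$. One uses a covering of $S$ if $\haus{n-2}(S)=0$, and logarithmic cut-offs if $S$ is finite. In particular, $\kappa$-stability does not depend on the choice of $S$.
\end{rem}

\section{Existence of non-trivial stationary triples}\label{sec:stat}

\subsection{Chains}
A \emph{$\delta$-chain} is a finite sequence in $\C$ whose consecutive terms are at distance $d\le\delta$. Let $W_\delta$ be the infimum of $\max_iF(\om_i)$ over all $\delta$-chains $(\om_i)$ from $\emptyset$ to $M$. The \emph{min-max value} is
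\[
W=\lim_{\delta\downarrow0}W_\delta=\sup_{\delta>0}W_\delta .
\]
It is finite, as one sees by covering $M$ with finitely many coordinate balls and filling them one at a time.

\begin{proposition}\label{prop:pass}
$W>\max\{F(\emptyset),F(M)\}$.
\end{proposition}

\begin{proof}
By \eqref{eq:coercive} and the relative isoperimetric inequality, $F(\om)\ge c\vol(\om)^{n/(n+1)}-C\vol(\om)$ if $\vol(\om)\le\vol(M)/2$. So, for a small $v>0$, $F$ has a positive lower bound on the sets with volume in $[v,2v]$. If $\delta<v$, every $\delta$-chain from $\emptyset$ to $M$ contains such a set. Hence $W>0=F(\emptyset)$. The same argument gives $W>F(M)$, because $F(\om)-F(M)$ is the energy of $M\setminus\om$ for the data $(g,-a,-h)$.
\end{proof}

The next lemma is a simple form of the interpolation results used in the Almgren--Pitts theory; compare \cite{Zhou}.

\begin{lemma}[Interpolation]\label{lem:interp}
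For every $\e>0$ there is $\delta>0$ with the following property. If $d(E,E')\le\delta$, then $E$ and $E'$ are joined by a finite sequence in $\C$ along which $F\le\max\{F(E),F(E')\}+\e$ and consecutive triples differ by at most $\e$ in total variation.
\end{lemma}

\begin{proof}
Fix a finite atlas and a small $r$, and cover $M$ by $J$ coordinate balls of radius $r$. Enlarge them to balls $B^1,\dots,B^J$ with radii in $(r,2r)$, whose bounding spheres are not charged by $T(E)$ or $T(E')$ and meet $E\triangle E'$ in total area at most $CJ\delta/r$. We choose $\delta$ so that this is at most $\e/2$.

Let $Q_j=B^j\setminus\bigcup_{i<j}B^i$, and let $c_j$ be the energy of $E'$ in $Q_j$ minus that of $E$. Then $\sum c_j=F(E')-F(E)$. Change $E$ into $E'$ one cell at a time, in increasing order of $c_j$. The partial sums of the $c_j$ form a convex sequence, so all the intermediate sets have $F\le\max\{F(E),F(E')\}+\e/2$.

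Two consecutive sets agree outside some $B^j$. It is thus enough to join any $\om\in\C$ to $\om\setminus B^j$. The sets $K_t=B^j\cap\{x_1<t\}$ are convex in the chart, so their boundaries have area at most $Cr^n$. Hence $F(\om\setminus K_t)\le F(\om)+Cr^n$, and $T(\om\setminus K_t)$ differs from the restriction of $T(\om)$ to $M\setminus K_t$ by at most $Cr^n$ in total variation. The mass of $T(\om)$ in $K_t$ is monotone in $t$, with jumps at most $Cr^n$. So finitely many values of $t$ give a sequence with steps at most $Cr^n$. It remains to fix $r$ with $Cr^n\le\e/2$.
\end{proof}

\subsection{Pull-tight}
Let $\T$ be the closure of $\{T(\om):F(\om)\le W+1\}$. By \eqref{eq:coercive}, $\T$ is compact and metrizable, and the component $\chi$ of each of its elements is the indicator of a set in $\C$. We fix a distance $\D$ on $\T$ with $\D(T(E),T(E'))\ge d(E,E')$. The energy is continuous on $\T$.

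\begin{theorem}\label{thm:tight}
There are $\delta_k\to0$ and finite sequences $(\om^k_i)_i$ from $\emptyset$ to $M$ such that
\begin{equation}\label{eq:fine}
\D\big(T(\om^k_i),T(\om^k_{i+1})\big)\le\delta_k,\qquad\max_iF(\om_i^k)\to W,
\end{equation}
and such that every element of the non-empty compact set
\[
\K=\Big\{T=\lim_{l\to\infty}T(\om^{k_l}_{i_l})\ :\ k_l\to\infty,\ F(T)=W\Big\}
\]
is stationary in $M$.
\end{theorem}

\begin{proof}
Lemma \ref{lem:interp} gives sequences satisfying \eqref{eq:fine}. We deform them as in \cite{CD,DD}.

Let $\T_0\subset\T$ be the closed set of stationary triples. Each $T\notin\T_0$ has a neighbourhood on which a fixed smooth tangential field has negative first variation. A partition of unity gives smooth tangential fields $X_T$, continuous in $T\in\T\setminus\T_0$ for the $C^2$ norm, with $\delta F(T)[X_T]<0$. The energy of $T$ decreases strictly along the flow of $X_T$ for a time which is locally bounded from below. After multiplying $X_T$ by a small positive continuous function of $T$, we may assume that this time exceeds $1$ and that $\|X_T\|_{C^2}\le\D(T,\T_0)$.

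Set $X_T=0$ on $\T_0$, and let $\Psi(T)$ be the image of $T$ under the time-one flow of $X_T$. Then $\Psi\colon\T\to\T$ is uniformly continuous, takes sets to sets, fixes $\T_0$, and lowers $F$ strictly outside $\T_0$.

Apply $\Psi$ to our sequences. Their ends do not move and their steps still tend to zero. So \eqref{eq:fine} holds with new $\delta_k$, the lower bound on the maximum coming from the definition of $W$. An element of the resulting set $\K$ has the form $\Psi(T)$ with $F(T)\le W=F(\Psi(T))$. Hence $T\in\T_0$ and $\Psi(T)=T$.
\end{proof}

\section{Existence of an almost minimizing triple}\label{sec:am}

\begin{defi}
A triple $T\in\K$ is \emph{$\e$-reducible} in an open set $U$ if the following holds. For every $\om$ with $F(\om)\le W+1$ and $\D(T(\om),T)<\e$, and for every $\delta>0$, there is a $\delta$-chain starting at $\om$ whose terms equal $\om$ outside $U$ and have $F\le F(\om)$, and whose last term has $F\le F(\om)-\e$. If $T$ is $\e$-reducible in $U$ for no $\e>0$, it is \emph{almost minimizing} in $U$.
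\end{defi}

Fix any distance inducing the topology of $M$. An \emph{admissible pair} is a pair of open sets of the form $\big(B_\rho(x),\,M\setminus\overline B_{4\rho}(x)\big)$. Its two members have disjoint closures. Moreover, given two admissible pairs, some member of the first and some member of the second have disjoint closures. Indeed, if $\rho'\le\rho$, the ball $\overline B_{\rho'}(x')$ either misses $\overline B_\rho(x)$ or lies in $\overline B_{3\rho}(x)$.

\begin{proposition}[Combinatorial argument]\label{prop:am}
Some $T\in\K$ is almost minimizing in at least one member of every admissible pair.
\end{proposition}

\begin{proof}
Suppose not. Then each $T\in\K$ is $\e_T$-reducible in both members of some admissible pair. Finitely many of the $\D$-balls with centre $T$ and radius $\e_T$ cover $\K$. Let $\e>0$ be smaller than their radii and than $W-\max\{F(\emptyset),F(M)\}$, and call $\om^k_i$ \emph{high} if $F(\om_i^k)\ge W-\e$. By the definition of $\K$, if $\e$ is small and $k$ is large, every high term lies in one of these balls. So we can assign to each high term $E$ one of finitely many admissible pairs. For each member $U$ of this pair there is a $\delta_k$-chain as in the definition, from $E$ to a set $E^U$ with $F(E^U)\le F(E)-\e$. Below, $o(1)$ refers to $k\to\infty$ and is uniform in $i$.

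\medskip\noindent\emph{Step 1: exchanging two deformations.}
Let $E,E'$ be equal or consecutive high terms, and let $U,U'$ be members of their respective pairs with disjoint closures. We claim that $E^U$ and $(E')^{U'}$ are joined by a $\delta_k$-chain with $F\le W-\e+o(1)$.

Take a smooth $\xi\colon M\to[0,1]$ equal to $1$ near $\overline U$ and to $0$ near $\overline{U'}$; only finitely many such functions are needed. Lemma \ref{lem:paste} and \eqref{eq:fine} give a set $\hat E$ with $F(\hat E)\le W+o(1)$, which equals $E$ near $\overline U$ and $E'$ near $\overline{U'}$, and is within $\delta_k$ of both. The deformations in $U$ and in $U'$ can be applied to $\hat E$ independently, and their effects on $F$ add up. Start from $\hat E$ with the deformation in $U$ completed. Carry out the deformation in $U'$, and then undo the one in $U$. At each stage one of the two is complete, so $F\le F(\hat E)-\e$. The first set is within $\delta_k$ of $E^U$ and the last is within $\delta_k$ of $(E')^{U'}$. This proves the claim.

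\medskip\noindent\emph{Step 2: the competitor.}
Let $E_1,\dots,E_l$ be a maximal run of consecutive high terms. The terms just before and after it are not high, so $F(E_1),F(E_l)\le W-\e+o(1)$. Go from $E_1$ to one of the sets $E_1^U$. By Step 1, we may pass from either deformation of $E_j$ to the other, and from one of them to a deformation of $E_{j+1}$. In this way we reach a deformation of $E_l$, which we undo. Doing so for every run gives a $\delta_k$-chain from $\emptyset$ to $M$ with $F\le W-\e+o(1)$. This contradicts $W_{\delta_k}\to W$.
\end{proof}

\section{Sheeting theorem, stable cones and compactness}\label{sec:comp}

Fix $\alpha\in(0,1)$. We say that a sequence of data \emph{converges} if it converges in $C^{1,\alpha}_{\rm loc}$ and the Ricci curvatures are locally uniformly bounded. The aim of this section is the following result.

\begin{theorem}[Compactness]\label{thm:comp}
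Let $(g_k,a_k,h_k)$ converge to $(g,a,h)$ in $U$. Suppose that $T_k\in\RR_\kappa(U)$ for the $k$-th data and that $T_k\to T$. Then $T\in\RR_\kappa(U)$, with a singular set satisfying \eqref{eq:dim}.
\end{theorem}

\subsection{Tilt estimate}
In this subsection and the next, $B_r$ is a ball centred at the origin in $\R^{n+1}$ or in $\HH$. Data on $B_2$ are \emph{$\e$-flat} if they are within $\e$ of flat data in $C^{1,\alpha}$ and $|\Ric|\le\e$. For small $\e$, choose a $g$-orthonormal frame $\mathbf e_0,\dots,\mathbf e_n$ which is $C^1$-close to the coordinate frame, with $\mathbf e_0=N$ on $P$ in the case of $\HH$. Write $\nu_i=\nu\cdot\mathbf e_i$ and $\nu'=(\nu_2,\dots,\nu_n)$. With $K=3n/(1-a_*)$, consider the one-homogeneous functions of $\nu$
\[
\varphi=|\nu|-a\nu_0,\qquad
G_0=\big(\nu_1^2+|\nu'|^2\big)^{1/2},\qquad
G_1=\big((\nu_0-a|\nu|)^2+K|\nu'|^2\big)^{1/2}.
\]
The function $\varphi$ is the test function of \cite{HS,LZZ}, $G_0$ is the tilt of \cite{SS}, and $G_1$ is, up to constants, the tilt of \cite{WZ}. We write $G$ for either $G_0$ or $G_1$, the latter being used only in $\HH$. Each of the three functions $\Phi$ satisfies
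\begin{equation}\label{eq:neumann}
\partial\Phi/\partial\nu_0=0\qquad\text{where }\nu_0=a|\nu|\text{ and }\Phi\ne0 .
\end{equation}
The next lemma is the algebraic content of the Schoen inequalities of \cite{SS,WZ}. A short proof is given in Appendix \ref{app}.

\begin{lemma}\label{lem:alg}
There is $c_1=c_1(n,a_*)>0$ such that $\tr(D^2_\nu G\,A^2)\ge c_1|A|^2$ whenever $|\nu|=1$, $G(\nu)>0$, and $A$ is a symmetric trace-free endomorphism of $\nu^\perp$.
\end{lemma}

\begin{proposition}\label{prop:tilt}
For all $\Lambda,\tau>0$ there is $\e>0$ with the following property. Let the data be $\e$-flat, and let $T\in\RR_1(B_2)$ with $\|V\|(B_2)\le\Lambda$. Then
\begin{equation}\label{eq:A2}
\int_{\s\cap B_1}|A|^2\le C(n,a_*,\Lambda).
\end{equation}
If moreover $\int_{B_1}G\,dV\le\e$, then $G\le4\tau$ on $\s\cap B_{1/2}$.
\end{proposition}

\begin{proof}
We may assume $4\tau\le c_1$. Constants may depend on $n,a_*,\Lambda$ and, when $G$ is involved, on $\tau$.

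\medskip\noindent\emph{Step 1: trace and Sobolev inequalities.}
Let $f\ge0$ be Lipschitz with compact support in $\s$. The divergence theorem for $f\mathbf e_0$ gives
\begin{equation}\label{eq:trace}
\int_{\partial\s}f\le C\int_\s\big(|\nabla f|+f\big).
\end{equation}
The Euclidean mean curvature of $\s$ is $O(1+|A|)$. So the Sobolev inequality of \cite{All,MS}, together with \eqref{eq:trace}, yields
\begin{equation}\label{eq:sob}
\|f\|_{L^{n/(n-1)}(\s)}\le C\int_\s\big(|\nabla f|+(1+|A|)f\big).
\end{equation}

\medskip\noindent\emph{Step 2: a Caccioppoli inequality.}
Let $\Phi$ be $\varphi$, or $G-t\varphi$ with $t\in[\tau,2\tau]$, and put $u=\Phi(x,\nu)$ on $\s$. Where $u\ge0$ the function $\Phi$ is smooth in $\nu$, and its $\nu$-derivatives are bounded in $C^1$ with respect to $x$. On this set define the tangent field $Z=A\,(D_\nu\Phi)^\top$. The Codazzi equation gives $|\dive_\s A|\le|\nabla h|+|\Ric|$, and $D_\nu\Phi\cdot\nu=u$ by homogeneity. Hence
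\[
\nabla u=Z+O(1),\qquad \dive_\s Z=\tr(D^2_\nu\Phi\,A^2)-|A|^2u+O(1+|A|).
\]
Differentiating $\nu\cdot N=a$ along $\partial\s$ shows that $A\eta=A(\eta,\eta)\eta+O(1)$. By \eqref{eq:neumann} we have $D_\nu\Phi\cdot N=0$, that is $D_\nu\Phi\cdot\eta=-u\cot\theta$. Therefore
\[
Z\cdot\eta=qu+O(1)\qquad\text{on }\partial\s .
\]
Let $\zeta$ be Lipschitz with compact support in $B_2\setminus S$, and set
\[
R=\int_{\{u>0\}}\big(|\nabla\zeta|^2+(1+|A|)\zeta^2\big).
\]
Since $u$ is bounded and $|\nabla u|\le C(1+|A|)$, we have $\int_\s|\nabla(u_+\zeta^2)|\le CR$, and then $\int_{\partial\s}u_+\zeta^2\le CR$ by \eqref{eq:trace}. Consequently
\begin{align*}
\int_\s|\nabla(u_+\zeta)|^2&=\int_\s u_+^2|\nabla\zeta|^2+\int_\s\nabla u\cdot\nabla(u_+\zeta^2)
=\int_\s Z\cdot\nabla(u_+\zeta^2)+O(R)\\
&=\int_\s|A|^2u_+^2\zeta^2+\int_{\partial\s}qu_+^2\zeta^2-\int_\s u_+\zeta^2\tr(D^2_\nu\Phi\,A^2)+O(R).
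\end{align*}
Now $D_\nu^2\varphi$ is the identity on $\nu^\perp$ and $\tr A=h$ is bounded. By Lemma \ref{lem:alg}, in both cases $\tr(D^2_\nu\Phi\,A^2)\ge c|A|^2-C(1+|A|)$. Thus \eqref{eq:stab} with $f=u_+\zeta$ gives
\begin{equation}\label{eq:cacc}
\int_\s u_+|A|^2\zeta^2\le C\int_{\{u>0\}}\big(|\nabla\zeta|^2+(1+|A|)\zeta^2\big).
\end{equation}
For $\Phi=\varphi\ge1-a_*$, Young's inequality turns this into $\int|A|^2\zeta^2\le C\int(|\nabla\zeta|^2+\zeta^2)$. By Remark \ref{rem:cut} and Fatou's lemma, the support of $\zeta$ may here be allowed to meet $S$. This proves \eqref{eq:A2}. Since $|A|$ is now locally integrable, the same cut-offs extend \eqref{eq:cacc}, and \eqref{eq:sob} with $f=u_+|\zeta|$, to all Lipschitz $\zeta$ with compact support in $B_2$.

\medskip\noindent\emph{Step 3: iteration.}
For $j\ge0$ set
\[
u_j=G-\tau(2-2^{-j})\varphi,\quad r_j=\tfrac12+2^{-j-1},\quad O_j=\{u_j>0\}\cap B_{r_j},\quad y_j=\int_{O_j}(1+|A|).
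\]
On $O_{j+1}$ we have $u_j\ge c2^{-j}$. Take $\zeta$ equal to $1$ on $B_{r_{j+1}}$ and supported in $B_{r_j}$, with $0\le\zeta\le1$ and $|\nabla\zeta|\le C2^j$. Then \eqref{eq:cacc} and \eqref{eq:sob} give
\[
\int_{O_{j+1}}(1+|A|)^2\le C8^jy_j,\qquad \hn(O_{j+1})\le(C4^jy_j)^{\frac n{n-1}} .
\]
By the Cauchy--Schwarz inequality, $y_{j+1}\le C^{j+1}y_j^{1+\frac1{2n-2}}$. Also $\hn(O_0)\le C\e$, so $y_0\le C\sqrt\e$ by \eqref{eq:A2}. If $\e$ is small it follows that $y_j\to0$. This means that $G\le2\tau\varphi\le4\tau$ on $\s\cap B_{1/2}$.
\end{proof}

\subsection{Sheeting theorem}
For flat data $G$ has two zeros $\nu^\pm$ on the unit sphere. They are $\pm\partial_0$ for $G_0$, and $a_0\partial_0\pm\sin\theta_0\,\partial_1$ for $G_1$. Let $\pi$ be the projection which forgets $x_0$ in the first case and $x_1$ in the second. Thus $\pi(B_r)$ is a disc in the first case and a half-disc in the second.

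\begin{theorem}\label{thm:sheet}
For every $\Lambda$ there are $\rho,\e,C>0$ with the following property. Let the data be $\e$-flat, and let $T\in\RR_1(B_2)$ satisfy $\|V\|(B_2)\le\Lambda$ and $\int_{B_1}G\,dV\le\e$. Then over $B_\rho$ the varifold $V$ is the sum of at most $C$ oriented smooth graphs over $D=\pi(B_{2\rho})$, possibly repeated. They satisfy Definition \ref{def:cap}(i), and their $C^{2,\alpha}$ norms on $\pi(B_\rho)$ are at most $C$.
\end{theorem}

\begin{proof}
Let $\sigma>0$ be small, to be fixed below. If $\e$ is small, Proposition \ref{prop:tilt} splits $\s\cap B_{1/2}$ into two open and closed parts $\s^\pm$, on which the normal is within $\sigma$ of $\nu^\pm$. We consider $\s^+$; the other part is treated in the same way. By Definition \ref{def:cap}(ii), $\s^+$ is embedded. If $G=G_0$, it has no boundary. If $G=G_1$, it meets $P$ exactly along its boundary. In both cases $\pi|_{\s^+}$ is a local diffeomorphism of manifolds with boundary.

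The compact set $S'=\pi(S\cap\overline B_{1/2})$ is $\haus{n-1}$-negligible. Hence almost every segment issuing from a given point of $D\setminus S'$ misses $S'$. It follows that any two points of $D\setminus S'$ are joined in $D\setminus S'$ by a path at most twice as long as their distance.

Along the lift to $\s^+$ of a path of length $\ell$, the function $x\cdot\nu^+$ varies by at most $C\sigma\ell$. Fix $\rho$ small in terms of $a_*$. Then a lift which starts in $B_\rho$, of a path in $D\setminus S'$ of length at most $\rho/\sigma$, cannot leave $B_{1/4}$. By properness, such a path can be lifted entirely. Lifts of one path from different points never meet, so they keep their order in the fibres of $\pi$.

Let $x\in\s^+\cap B_\rho$ with $\pi(x)\notin S'$. We claim that every loop in $D\setminus S'$ based at $\pi(x)$, of length at most $30\rho$, lifts from $x$ to a closed loop. Otherwise, repeating the loop produces a strictly monotone sequence of at least $c/\sigma$ points in the fibre of $x$. From each of them lift all the segments which issue from $\pi(x)$ and miss $S'$. We obtain $c/\sigma$ disjoint subsets of $\s^+$, each of which projects onto almost all of $D$. For $\sigma$ small this contradicts $\|V\|(B_2)\le\Lambda$.

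By the claim, lifting paths of length at most $8\rho$ from $x$ defines a smooth function on $D\setminus S'$, with bounded gradient, whose graph lies in $\s^+$. This function is Lipschitz, so it extends to $D$. On $D\setminus S'$ it solves the prescribed mean curvature equation, together with the conormal condition $\nu\cdot N=a$ if $D$ is a half-disc. Since the gradient is bounded and $\haus{n-1}(S')=0$, it is a weak solution on all of $D$. Lipschitz weak solutions of this uniformly elliptic problem are smooth, with local $C^{2,\alpha}$ estimates \cite[Chapters 4 and 10]{LU}.

The multiplicity is constant on each graph, since $D\setminus S'$ is connected. Two graphs in $\s^+$ are either equal or disjoint over $D\setminus S'$, and the graphs cover almost all of $\s^+\cap B_\rho$. The mass bound limits their number, counted with multiplicity.
\end{proof}

We call a triple for flat data \emph{planar} if $\int G\,dV=0$ for one of the two tilts, after a rotation which fixes $\partial_0$ in the case of $\HH$. A point is \emph{good} for $T$ if some tangent triple at that point is planar.

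\begin{lemma}\label{lem:good}
Under the assumptions of Theorem \ref{thm:comp}, $T$ is stationary and its good points form an open set $U_0$. Over $U_0$, $V$ is carried by a $\kappa$-stable capillary hypersurface $\s$ with locally constant integer multiplicity. Locally in $U_0$ and up to subsequences, the sheets of $T_k$ converge to those of $\s$ as $C^2$ graphs.
\end{lemma}

\begin{proof}
Stationarity passes to the limit. Let $x$ be good. After a suitable fixed dilation about $x$, Theorem \ref{thm:sheet} applies to $T_k$ for all large $k$, with $\Lambda$ given by Proposition \ref{prop:mono}(a) for $T$. So near $x$ the varifold $V$ is a finite sum of $C^2$ limits of graphs. These satisfy Definition \ref{def:cap}(i) and are therefore smooth.

We check (ii). Two limit graphs are tangent at every common point over the interior of $D$. Otherwise two graphs of $T_k$ would cross transversally along an $(n-1)$-dimensional set, which cannot be contained in the singular set of $T_k$. If two limit graphs over a half-disc have a common boundary point, their boundaries are tangent there, since otherwise the graphs would cross transversally at nearby interior points. This gives (ii) for graphs with opposite orientations.

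If the orientations agree, the difference $v$ of the two functions solves a linear elliptic equation, with a homogeneous oblique condition on the flat part of $\partial D$. Moreover $\nabla v=0$ at the interior zeros of $v$. By Hopf's lemma, either $v\equiv0$ or $v$ has no interior zero. In the second case Hopf's lemma also excludes zeros on the flat boundary. So such graphs are equal or disjoint, and $V$ is carried near $x$ by a capillary hypersurface. All points near $x$ are then good.

Finally, let $f\in C^1_c(\s)$ be supported in one component. Since $(\iota,\nu)$ is a proper embedding, $f$ extends to a $C^1$ function of $(x,\nu)$ with compact support over $U_0$. Use it in \eqref{eq:stab} for $T_k$, weighting each component by its multiplicity. Letting $k\to\infty$ and dividing by the multiplicity of the chosen component gives \eqref{eq:stab} for $f$.
\end{proof}

\subsection{Stable cones}
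We use the following classification.

\begin{theorem}\label{thm:cones}
Let $\mathbf C$ be an $l$-dimensional two-sided immersed minimal cone in $\R^{l+1}\setminus\{0\}$, with smooth compact connected link. Suppose that $\mathbf C$ is stable. Then it is totally geodesic in each of the following cases:
\begin{enumerate}
\item[(a)] \textup{(Simons \cite{Sim})} $\partial\mathbf C=\emptyset$ and $2\le l\le6$;
\item[(b)] \textup{(Wang--Zhang \cite{WZ})} $\mathbf C$ lies in a half-space, $\partial\mathbf C$ lies in the bounding hyperplane, the contact angle is a constant $\theta_0$, and $2\le l<n(\theta_0)$.
\end{enumerate}
\end{theorem}

Part (b) builds on \cite{CEL,PTV}. It is the only result that we take from a preprint, and it affects only the value of $n_*$. The case $l=2$ is trivial, because one principal curvature of a cone vanishes, and with this case alone all our proofs go through with $n_*=3$.

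Call \emph{limit cone} a triple on $\R^{n+1}$ or $\HH$ which satisfies $x\cdot\nu=0$ almost everywhere and is a limit of triples $T_j\in\RR_{\kappa_j}(B_j)$, where $\kappa_j\to0$ and the data converge to flat ones. By Proposition \ref{prop:mono}(b) and a diagonal argument, the tangent triples of the limit $T$ in Theorem \ref{thm:comp} are limit cones. So are the tangent triples of any limit cone.

\begin{proposition}\label{prop:planar}
Let $T$ be a limit cone with an axis $L$ of dimension $k$. Suppose that $k>n-7$ in the case of $\R^{n+1}$, and that $k>n-n(\theta_0)$ in the case of $\HH$. Then $T$ is planar.
\end{proposition}

\begin{proof}
We use downward induction on $k$. If $k\ge n$, then $G_0=0$ almost everywhere, after a rotation.

Let $k\le n-1$ and $y\notin L$. Every tangent triple at $y$ has the axis $L+\R y$. Since $n(\theta_0)\le7$, the induction hypothesis shows that $y$ is good, whether or not $y\in P$. By Lemma \ref{lem:good}, $V$ is carried outside $L$ by a stable minimal capillary hypersurface $\s$. Also $\|V\|(L)=0$ by Proposition \ref{prop:mono}(a). The position field and the constant fields in $L$ are tangent to $\s$ and to $\partial\s$. Hence $\s=\mathbf C\times L$, where $\mathbf C$ is a cone of dimension $l=n-k$ with smooth compact link.

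\medskip\noindent$\bullet$ \emph{The case $l\ge2$.}
Test functions which vary slowly along $L$ show that $\mathbf C$ is stable. By Theorem \ref{thm:cones}, the components of $\s$ are hyperplanes or half-hyperplanes, with $L$ removed. We now use Definition \ref{def:cap}(ii), recalling that $\dim L<n-1$.

In $\R^{n+1}$, two different hyperplanes would cross outside $L$, so $G_0=0$ after a rotation. In $\HH$, the hyperplane $P$ cannot occur together with a half-hyperplane, whose edge it contains. If only $P$ occurs, then $G_0=0$. Otherwise the normals have the form $a_0\partial_0+\sin\theta_0\,\bar\nu_i$, with unit vectors $\bar\nu_i\in P$. If $\bar\nu_i\ne\pm\bar\nu_j$, the intersection of the two corresponding hyperplanes is not contained in $P$, and the sheets cross in the open half-space. So the $\bar\nu_i$ agree up to sign, and $G_1=0$ after a rotation.

\medskip\noindent$\bullet$ \emph{The case $l=1$.}
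Now $\s$ consists of finitely many half-hyperplanes $\R_+\omega\times L$, where $\omega\in L^\perp$ is a unit vector. Each has a constant normal $\nu_*$. Let $\s_j$ and $S_j$ be the hypersurfaces and the singular sets of the approximating triples. Write $x=(y,z)\in L^\perp\times L$, and let $Q=\{|y|\le r,\ |z|\le\frac12\}$ with $r$ small. Since $\|V\|(Q)\le Cr$, the bound \eqref{eq:A2} gives
\[
\limsup_{j\to\infty}\int_{\s_j\cap Q}|A|\le C\sqrt r .
\]
By the coarea formula and Sard's theorem, for large $j$ there is $z_j$ with the following properties: it is a regular value of $z$ on $\s_j$ and on $\partial\s_j$; the plane $\{z=z_j\}$ misses $S_j$; and the total variation of the normal along the curves $\s_j\cap Q\cap\{z=z_j\}$ is at most $C\sqrt r$.

Fix a half-hyperplane of $\s$. By Lemma \ref{lem:good}, the slice contains a point with $y$ close to $r\omega/2$ and normal close to $\nu_*$. On the maximal arc through this point, the normal stays within $C\sqrt r$ of $\nu_*$. So the arc is a graph of slope at most $C\sqrt r$ over an interval of the line $\R\omega$, and it lies within $Cr^{3/2}$ of that line. Each of its ends lies on $\{|y|=r\}$ or on $\partial\s_j$.

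In $\R^{n+1}$, each arc runs across the whole disc $\{|y|\le r\}$. If $r$ is small, two arcs which follow different lines must meet, with normals that are neither equal nor opposite. This violates (ii) for $\s_j$. So there is only one line, and $G_0=0$ after a rotation.

In $\HH$, suppose first that $\omega\notin P$. The arc cannot approach $-r\omega$, so it ends on $\partial\s_j$ at a point with $|y|\le Cr^{3/2}$. Letting $j\to\infty$ and then $r\to0$, we obtain $\nu_*\cdot\partial_0=a_0$. If instead $\omega\in P$, then $\nu_*=\pm\partial_0$. The arc cannot reach $\partial\s_j$, so it runs across the half-disc within $Cr^{3/2}$ of $P$. It would then meet any arc of the first kind, again violating (ii). So only one kind occurs. In the first case $G_1=0$ after a rotation, and in the second $G_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Let $S$ be the set of points of $U$ which are not good. It satisfies \eqref{eq:dim} by Propositions \ref{prop:planar} and \ref{prop:mono}(c). In particular $\haus{n-2}(S)=0$, and $\|V\|(S)=0$ by Proposition \ref{prop:mono}(a). Lemma \ref{lem:good} gives the rest.
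\end{proof}

\begin{rem}\label{rem:rough}
The estimates above involve only the $C^{1,\alpha}$ norms of the data and the bound on the Ricci curvature. Third derivatives of $\s$ occur only in the Codazzi equation, at interior points. Hence Sections \ref{sec:angle} and \ref{sec:comp} also apply when $a$ is constant, $h=0$, and $g$ is the pull-back of the Euclidean metric by a $C^{2,\alpha}$ diffeomorphism. In that case capillary hypersurfaces are understood to be $C^{2,\alpha}$ up to the boundary; their interiors are smooth in the Euclidean coordinates.
\end{rem}

\section{Penalized minimizers}\label{sec:pen}

This section contains the key step.

\begin{proposition}\label{prop:pen}
Let $T=(V,\psi,\chi)\in\K$ be almost minimizing in $U$. Then there is $T'=(V',\psi',\chi)\in\T$ with $e_{T'}=e_T$, which belongs to $\RR_\kappa(U)$ and has a singular set satisfying \eqref{eq:dim}. The constant $\kappa$ depends only on $a_*$ and on bounds for $\Ric$, $\nabla h$, $\nabla a$ and the second fundamental form of $\pM$.
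\end{proposition}

We need the regularity theory for almost minimizers. It is classical in the interior. At the boundary it is due to De Philippis and Maggi, \cite[Theorem 1.10]{DM1} and \cite[Theorem 1.5]{DM2}; their results apply because in a chart the Riemannian area is given by a regular elliptic integrand.

\begin{theorem}\label{thm:DM}
Let $\Xi\in\C$. Suppose that for every point of $U$ there are a neighbourhood $B$ and a constant $\Lambda$ such that $F(\Xi)\le F(\om)+\Lambda\,d(\om,\Xi)$ whenever $\om=\Xi$ outside $B$. Then, outside a closed set $S$ with $\haus{n-2}(S)=0$, the closure of $\partial^*\Xi\setminus\pM$ in $U$ is an embedded $C^{1,\beta}$ hypersurface, for some $\beta>0$. It meets $\pM$ exactly along its boundary, and there $\nu\cdot N=a$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:pen}]
By definition there are $\e_k\to0$, $\delta'_k>0$ and sets $\om_k$ with $F(\om_k)\le W+1$ and $T(\om_k)\to T$, for which the following holds. Let $\mathcal A_k$ be the class of the last terms of those $\delta'_k$-chains which start at $\om_k$, equal $\om_k$ outside $U$, and have $F\le F(\om_k)$. Then
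\begin{equation}\label{eq:am}
F(\om)\ge F(\om_k)-\e_k\qquad\text{for all }\om\in\mathcal A_k .
\end{equation}
The class $\mathcal A_k$ is $d$-compact. Indeed the perimeters are bounded, and a limit of elements of $\mathcal A_k$ has $F\le F(\om_k)$ and lies within $\delta_k'$ of one of them.

Choose $\xi_j\in C^\infty(M)$, $j\ge1$, with $\|\xi_j\|_{C^j}\le1$ and with dense span in $C(M)$. Define
\[
\Pi(\om)=\Big(2^{-j}\int\xi_j\,de_\om,\ 2^{-j}\int_\om\xi_j\Big)_{j\ge1}\in\ell^2 ,
\]
and, with $\lambda_k=\sqrt{\e_k}$,
\[
F_k(\om)=F(\om)+\lambda_k\,|\Pi(\om)-\Pi(\om_k)|^2 .
\]
The map $\Pi$ is bounded on $\mathcal A_k$, uniformly in $k$. From now on $k$ is large.

\medskip\noindent\emph{Step 1: $F_k$ has a minimizer $\Xi_k$ in $\mathcal A_k$.}
Take a minimizing sequence $E_l\to\Xi_k\in\mathcal A_k$ along which the energy measures converge. By lower semicontinuity, their limit is $e_{\Xi_k}+\mu$ with $\mu\ge0$. Then $\lim F(E_l)=F(\Xi_k)+\mu(M)$ and $|\lim\Pi(E_l)-\Pi(\Xi_k)|\le\mu(M)$. Hence
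\[
F_k(\Xi_k)\le\lim_lF_k(E_l)-(1-C\lambda_k)\,\mu(M),
\]
and $\Xi_k$ is a minimizer. From $F_k(\Xi_k)\le F_k(\om_k)=F(\om_k)$ and \eqref{eq:am} we get
\begin{equation}\label{eq:close}
|\Pi(\Xi_k)-\Pi(\om_k)|^2\le\sqrt{\e_k}.
\end{equation}

\medskip\noindent\emph{Step 2: linearization.}
Let $\om\in\C$ equal $\Xi_k$ outside $U$, with $d(\om,\Xi_k)\le\delta_k'$. If $F_k(\om)<F_k(\Xi_k)$, then $F(\om)\le F_k(\om)<F(\om_k)$. So $\om\in\mathcal A_k$, which is absurd. Thus $F_k(\om)\ge F_k(\Xi_k)$. Expanding the square, we find that all such $\om$ satisfy
\begin{equation}\label{eq:lin}
F_k'(\Xi_k)\le F'_k(\om)+\lambda_k\,|\Pi(\om)-\Pi(\Xi_k)|^2,
\end{equation}
where
\[
F_k'(\om)=F(\om)+2\lambda_k\big(\Pi(\Xi_k)-\Pi(\om_k)\big)\cdot\Pi(\om)=\int w_k\,de_\om-\int_\om\tilde h_k .
\]
By the choice of the $\xi_j$, we have $w_k\to1$ and $\tilde h_k\to h$ in $C^\infty(M)$. So $F_k'$ is exactly the capillarity energy for the data
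\[
(g_k,a,h_k)=\big(w_k^{2/n}g,\ a,\ w_k^{-(n+1)/n}\tilde h_k\big),
\]
and these converge smoothly to $(g,a,h)$.

\medskip\noindent\emph{Step 3: $\Xi_k$ satisfies the hypothesis of Theorem \ref{thm:DM} for $F_k'$.}
Fix $k$ and $x\in U$. Let $B=B_r(x)\Subset U$ have volume less than $\delta'_k$. Let $E$ minimize $F_k'+d(\cdot,\Xi_k)$ among the sets which equal $\Xi_k$ outside $B$, and put
\[
\Delta=F'_k(\Xi_k)-F_k'(E)\ \ge\ d(E,\Xi_k).
\]
It suffices to show that $\Delta=0$ for small $r$, since then $E=\Xi_k$.

A set obtained by pasting $\Xi_k$ and $E$ is at least as close to $\Xi_k$ as $E$ is. By minimality, its energy $F_k'$ is at least $F'_k(E)$. So Lemma \ref{lem:paste}, applied to $F_k'$, gives
\[
\int\xi\,w_k\,d(e_{\Xi_k}-e_E)\ge-C(1+\Lip\xi)\,\Delta
\]
for every Lipschitz $\xi\colon M\to[0,1]$. Apply this also to $1-\xi$, and note that $\int w_k\,d(e_{\Xi_k}-e_E)\le C\Delta$. We obtain
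\[
\Big|\int\xi\,w_k\,d(e_{\Xi_k}-e_E)\Big|\le C(1+\Lip\xi)\,\Delta .
\]
By linearity this applies to the functions $\xi_j/w_k$. Hence $|\Pi(E)-\Pi(\Xi_k)|\le C\Delta$, with $C$ independent of $r$, and \eqref{eq:lin} gives $\Delta\le C\Delta^2$. On the other hand,
\[
\Delta\le C\hn(\partial^*\Xi_k\cap\overline B)+Cr^n\to0\qquad\text{as }r\to0 .
\]
Therefore $\Delta=0$ for small $r$.

\medskip\noindent\emph{Step 4: $T(\Xi_k)\in\RR_\kappa(U)$ for the data $(g_k,a,h_k)$.}
In this step geometric quantities refer to $g_k$. Let $X$ be a smooth tangential field with compact support in $U$, and let $\Xi^t$ be the image of $\Xi_k$ under its flow. Since $|\Pi(\Xi^t)-\Pi(\Xi_k)|=O(t)$, inequality \eqref{eq:lin} shows that $T(\Xi_k)$ is stationary in $U$ and that
\begin{equation}\label{eq:second}
\frac{d^2}{dt^2}\Big|_{t=0}F_k'(\Xi^t)\ge-2\lambda_k\Big|\frac d{dt}\Big|_{t=0}\Pi(\Xi^t)\Big|^2 .
\end{equation}
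By Step 3, Theorem \ref{thm:DM} and elliptic regularity, $T(\Xi_k)$ is regular in $U$, with an embedded hypersurface $\s_k$ of multiplicity one.

Given $f\in C_c^\infty(\s_k)$, choose $X$ vanishing near the singular set, with $X\cdot\nu=f$ on $\s_k$. For smooth $\xi$, stationarity with respect to $\xi X$ gives
\[
\frac d{dt}\Big|_{t=0}\int\xi\,w_k\,de_{\Xi^t}=\int_{\s_k}(\partial_\nu\xi+h_k\xi)f,
\qquad\text{while}\qquad
\frac d{dt}\Big|_{t=0}\int_{\Xi^t}\xi=\int_{\s_k}\xi f .
\]
The areas of the $\s_k$ are bounded. So the right-hand side of \eqref{eq:second} is at least $-C\lambda_k\int_{\s_k}f^2\ge-\int_{\s_k}f^2$. The left-hand side is given by the second variation formula (see \cite[Appendix]{RS}; the derivatives of $h_k$ and $a$ contribute the two extra terms):
\[
\int_{\s_k}\Big(|\nabla f|^2-\big(|A|^2+\Ric(\nu,\nu)+\partial_\nu h_k\big)f^2\Big)
-\int_{\partial\s_k}\Big(q+\frac{D_{\bar\nu}N\cdot\bar\nu}{\sin\theta}-\frac{\partial_{\bar\nu}a}{\sin^2\theta}\Big)f^2 ,
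\]
where $\bar\nu=(\nu-aN)/\sin\theta$. Hence $\s_k$ is $\kappa$-stable, with $\kappa$ as in the statement.

\medskip\noindent\emph{Step 5: conclusion.}
A subsequence of $T(\Xi_k)$ converges to some $T'\in\T$. The limit is the same whether we use $g$ or $g_k$. By \eqref{eq:close} and the density of the span of the $\xi_j$, the triples $T'$ and $T$ have the same energy measure and the same $\chi$. Theorem \ref{thm:comp} completes the proof.
\end{proof}

\section{Regularity of the min-max limit}\label{sec:reg}

\subsection{Proof of Theorem \ref{thm:main}}
We first check that the triples given by Proposition \ref{prop:pen} in different open sets agree.

\begin{lemma}\label{lem:unique}
Two elements of $\T$ which are regular in $U$, and have the same energy measure and the same $\chi$, coincide over $U$.
\end{lemma}

\begin{proof}
Over $U$, both varifolds are carried by one rectifiable set. Each is determined by the integer multiplicities $m_+,m_-$ of the two orientations of its tangent planes. Outside $\pM$, the energy measure determines $m_++m_-$, and \eqref{eq:green} determines $m_+-m_-$.

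On $\pM$, let $m_+$ correspond to $N$. By \eqref{eq:green}, $m_+-m_-+\psi$ is almost everywhere the trace of $\chi$, which is $0$ or $1$. So $\psi\in\{0,1\}$, and $\chi$ determines the parity of $m_++m_-+\psi$. Where the two functions $\psi$ differ, the two values of $m_++m_-$ thus differ by an odd integer. This can happen only on a null set, because the densities $m_++m_-+a\psi$ agree and $|a|<1$. Hence $\psi$, $m_+$ and $m_-$ agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $T$ be given by Proposition \ref{prop:am}. It is stationary and $F(T)=W$. We construct a triple $T'=(V',\psi',\chi)$ with $e_{T'}=e_T$, which is regular in $M$ and satisfies \eqref{eq:dim}.

If every point is the centre of a ball in which $T$ is almost minimizing, then $T'$ is obtained directly from Proposition \ref{prop:pen} and Lemma \ref{lem:unique}.

Otherwise there is $p\in M$ such that $T$ is almost minimizing in $M\setminus\overline B_\rho(p)$ for every $\rho>0$. The same two results give $T'\in\RR_\kappa(M\setminus\{p\})$, which we extend to $M$ without mass at $p$. By Proposition \ref{prop:mono}(a) for $T$, we have $e_{T'}=e_T$ on all of $M$ and $\|V'\|(B_r(p))\le Cr^n$. Cutting off a test field in $B_r(p)$ therefore produces an error $O(r^{n-1})$. So $T'$ satisfies \eqref{eq:green} and is stationary in $M$. If we add $p$ to its singular set, the latter is $\haus{n-2}$-negligible for $n\ge3$ and equals $\{p\}$ for $n=2$. Hence $T'\in\RR_\kappa(M)$. Theorem \ref{thm:comp}, applied to the constant sequence $T'$, shows that the singular set can be taken to satisfy \eqref{eq:dim}.

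In both cases $F(T')=W$. If $V'=0$, then \eqref{eq:green} forces $T'$ to be $T(\emptyset)$ or $T(M)$, contrary to Proposition \ref{prop:pass}. So the capillary hypersurface of $T'$ is not empty.
\end{proof}

By Proposition \ref{prop:pen} and Lemma \ref{lem:unique}, the triple just constructed also has the following property:
\begin{equation}\label{eq:pairs}
T'\in\RR_\kappa(U)\quad\text{for at least one member $U$ of every admissible pair.}
\end{equation}

\subsection{Proof of Corollary \ref{cor:main}}\mbox{}

\medskip\noindent\emph{Step 1: existence for boundaries of class $C^{2,\alpha}$.}
Write $M$ as the image of a smooth domain $M_0$ under a $C^{2,\alpha}$ diffeomorphism. After decreasing $\alpha$, this map is a $C^{2,\alpha}$ limit of smooth embeddings. Pulling back the Euclidean metric, we get smooth metrics $g_k$ on $M_0$, with zero curvature, which converge in $C^{1,\alpha}$ to a metric $g$ isometric to $M$.

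Let $T_k$ be the triples constructed above for the data $(g_k,\cos\theta,0)$, where one fixed distance on $M_0$ defines the admissible pairs. The min-max values are bounded. The gap in Proposition \ref{prop:pass} and the constant $\kappa$ are uniform in $k$. So a subsequence of $T_k$ converges to a stationary triple $T$ with $V\ne0$, whose component $\chi$ is the indicator of a set $\om$.

For each admissible pair, infinitely many $T_k$ satisfy \eqref{eq:pairs} with the same member. By Theorem \ref{thm:comp} and Remark \ref{rem:rough}, $T$ satisfies \eqref{eq:pairs}. Hence $T$ belongs to $\RR_\kappa$ either near every point, or in the complement of one point. As in the previous proof, $T$ is regular in $M$ and satisfies \eqref{eq:dim}. Let $\s$ be its hypersurface.

\medskip\noindent\emph{Step 2: the structure of $\s$.}
Every component $\s'$ of $\s$ has non-empty boundary. Otherwise the divergence theorem for the position field, with the cut-offs of Remark \ref{rem:cut}, would give $n\hn(\s')=0$.

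If an interior point of $\s'$ lay on $\pM$, the strong maximum principle would give $\s'\subset\pM$. This is incompatible with the contact angle.

Two minimal graphs which are tangent wherever they meet are equal or disjoint, by Hopf's lemma. So the double points of $\iota$ form an open subset of the interior of $\s$. By properness and Definition \ref{def:cap}(ii), this subset is also closed in the interior. If it were not empty, it would contain the interior of a component. At a boundary point of that component we would then find two sheets with opposite normals, and (ii) would give $\cos\theta=0$. So the interior of $\s$ is embedded.

Finally, by \eqref{eq:green}, the jump of $\chi$ across $\s$ equals the multiplicity. Hence the multiplicity is one and $T=T(\om)$.\qed

\appendix
\section{Proofs of Proposition \ref{prop:mono} and Lemma \ref{lem:alg}}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:mono}]
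In the interior, $V$ has bounded generalized mean curvature, and all three statements are classical \cite{All,Wh}. Near $\pM$ we argue as in \cite{GJ,DD}. Let $\tilde V$ be the sum of $V$, with the orientation forgotten, and of $\pM$ with the weight $1+a\psi\ge1-a_*$. For tangential $X$, stationarity gives
\[
|\delta\tilde V[X]|=\Big|\int h\,X\cdot\nu\,dV-\int_{\pM}\psi\,\nabla a\cdot X\Big|\le C\int|X|\,d\|\tilde V\| .
\]
In the coordinates centred at a point of $\pM$, the fields $\gamma(|y|)y$ are tangential, and
\[
\dive_{\nu^\perp}(\gamma y)=n\gamma+|y|\gamma'\Big(1-\frac{(y\cdot\nu)^2}{|y|^2}\Big)+O(|y|)\big(|\gamma|+|y||\gamma'|\big).
\]
The usual choice of $\gamma$ shows that $e^{Cr}r^{-n}\|\tilde V\|(B_r)$ is non-decreasing. For flat data $C=0$, and the increment between two radii is the integral of $(y\cdot\nu)^2|y|^{-n-2}\,dV$ over the annulus.

Together with interior monotonicity, this gives (a) and the existence of tangent triples. For a tangent triple the mass ratio at the origin is constant, which gives (b).

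The density $\Theta$ of $\tilde V$ on the boundary is upper semicontinuous, also along blow-up sequences. For a tangent triple it is homogeneous of degree zero, and $L=\{z\in P:\Theta(z)=\Theta(0)\}$ is a linear subspace. The mass ratio is constant at each $z\in L$, so $(y-z)\cdot\nu=0$ almost everywhere. Thus $L$ is an axis. By Almgren's stratification theorem in the form of \cite[Section 2]{Wh}, the points of $\pM$ at which every such $L$ has dimension at most $k$ form a set of dimension at most $k$. This gives (c).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:alg}]
Since $G$ is bounded on the unit sphere, it suffices to bound $G\tr(D^2G\,A^2)$ from below.

The form $G_0D^2G_0$ is the orthogonal projection onto $\{\mathbf e_0,\nu\}^\perp$. Let $f_1,\dots,f_n$ be an orthonormal basis of $\nu^\perp$ such that $f_2,\dots,f_n$ span this space. Since $A$ is symmetric and trace-free, $|Af_1|^2\le(n-1)\sum_{i\ge2}|Af_i|^2$. Hence
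\[
G_0\tr(D^2G_0\,A^2)=\sum_{i\ge2}|Af_i|^2\ge\frac{|A|^2}n .
\]

For $G_1$ we may assume, by continuity, that $\nu'=\rho\,\omega$ with $\rho>0$ and $|\omega|=1$. Put $t=\nu_0-a$, $s^2=1-a^2$ and $b=t\omega-\rho\,\mathbf e_0$. Let $f_3,\dots,f_n$ be an orthonormal basis of $\{\mathbf e_0,\mathbf e_1,\omega\}^\perp$. For $v\perp\nu$, differentiating twice gives
\[
G_1D^2G_1(v,v)=K\frac{(b\cdot v)^2}{G_1^2}+K\sum_{i\ge3}(f_i\cdot v)^2-at\,|v|^2 .
\]
Since $b\cdot\nu=-a\rho$, the projection $b^\top$ of $b$ onto $\nu^\perp$ satisfies $|b^\top|^2=t^2+s^2\rho^2$. As $K\ge s^2$, it follows that $K|b^\top|^2\ge s^2G_1^2$. Let $f_2=b^\top/|b^\top|$, and complete $f_2,\dots,f_n$ to an orthonormal basis of $\nu^\perp$ by a vector $f_1$. Write $p=|Af_2|$ and $r^2=\sum_{i\ge3}|Af_i|^2$. Since $at\le|a|(1-|a|)$,
\[
G_1\tr(D^2G_1\,A^2)\ge s^2p^2+Kr^2-|a|(1-|a|)\,|A|^2 .
\]
Because $A$ is symmetric and trace-free,
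\[
Af_1=(-A_{22}f_1+A_{12}f_2)+\sum_{i\ge3}(-A_{ii}f_1+A_{1i}f_i),
\qquad\text{so}\qquad|Af_1|\le p+\sqrt n\,r .
\]
With $\gamma=1-a_*$, this yields
\[
|A|^2\le(2+\gamma)p^2+\Big(1+n+\frac n\gamma\Big)r^2\le(2+\gamma)p^2+Kr^2 .
\]
Therefore
\[
G_1\tr(D^2G_1\,A^2)\ge\Big(\frac{1-a^2}{2+\gamma}-|a|(1-|a|)\Big)|A|^2
=\frac{(1-|a|)\big(1-(1+\gamma)|a|\big)}{2+\gamma}\,|A|^2\ge\frac{\gamma^3}3\,|A|^2 .\qedhere
\]
\end{proof}

\end{document}
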